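# A DIVERGENCE CRITERION FOR LARGE FINITELY PRESENTED GROUPS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper is about recognising *large* groups, which are those with a finite index subgroup that maps onto a non-abelian free group. Lackenby [7] proved that a finitely presented group $G$ is large exactly when it has finite index subgroups $G_1\ge G_2\ge\dots$, all normal in $G_1$, such that

(i) every $G_i/G_{i+1}$ is abelian;

(ii) $(\log[G_i:G_{i+1}])/[G:G_i]\to\infty$;

(iii) $\limsup_i d(G_i/G_{i+1})/[G:G_i]>0$.

As usual, $d(\ )$ is the least number of generators. We will show that normality, (i) and (ii) can all be deleted, and that (iii) can be weakened to the divergence of a sum.

For a subgroup $J$ of a group $H$, let $d(H,J)$ be the least number of elements that, together with $J$, generate $H$. When $J$ is normal, this is $d(H/J)$.

**Theorem 1.1.** *For a finitely presented group $G$, the following are equivalent:*

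1. *$G$ is large;*
2. *$G$ has finite index subgroups $G_1>G_2>\dots$ such that*
$$\sum_{i=1}^\infty \frac{d(G_i,G_{i+1})}{[G:G_i]}=\infty .$$

The strongest earlier result of this kind that we know of is also due to Lackenby [9, Theorem 1.14]. It dispenses with (ii), but it requires each $G_i/G_{i+1}$ to be an elementary abelian $p$-group, for one fixed prime $p$, and it requires the terms of the sum to be bounded away from zero. In Theorem 1.1, the quotients may be arbitrary finite groups, or merely coset spaces, and the terms may decay like $1/(i\log i)$.

The implication $(2)\Rightarrow(1)$ comes from an explicit statement about finite series.

**Theorem 1.2.** *Let $G=\langle S\mid R\rangle$ be a finite presentation whose relations have total length $L$. Let $G_1>\dots>G_k$ be finite index subgroups of $G$, and let $N_i$ be the intersection of the conjugates of $G_{i+1}$ in $G_i$. If*
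$$\sum_{i=1}^{k-1}\frac{d(G_i,G_{i+1})}{[G:G_i]}>650\,(|S|+L),$$
*then some $N_i$ maps onto a non-abelian free group.*

We will see that this bound is optimal, apart from the constant.

The proof studies partitions of the vertices of finite covers of a presentation 2-complex. Two operations alternate. We merge pieces of the partition, which reduces the number of edges between different pieces. We then pass to the next cover, where each piece falls apart at no expense, because it carries too few generators. The idea of alternately merging and separating clusters comes from Hutchcroft and Pete's proof that Kazhdan groups have cost one [6]; a version using partitions is due to Grabowski, Jardón-Sánchez and Mellick [5]. Those arguments take place on auxiliary probability spaces, whereas here the prescribed finite covers must do the separating. The free quotient is produced by a variant of the Euler characteristic argument in [7, §4].

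The *rank gradient* of a finitely generated group $G$ is the infimum of $(d(H)-1)/[G:H]$ over its finite index subgroups $H$. For a finitely generated profinite group, one uses open subgroups and topological generators (see [12]).

**Corollary 1.3.** *A finitely presented group is large if and only if some finite index subgroup has a homomorphism, with dense image, to a profinite group of positive rank gradient. In particular, it is large if its profinite completion has positive rank gradient.*

For pro-$p$ groups, this is a theorem of Lackenby [9]. Finite generation would not suffice, because of the torsion groups of Osin [13] and Schlage-Puchta [14]. The method also applies to the rank gradient of $G$ itself when $G$ is *LERF*, meaning that every finitely generated subgroup is an intersection of finite index subgroups.

**Corollary 1.4.** *A finitely presented LERF group with positive rank gradient is large.*

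These corollaries are proved in §5.

Part of the argument makes no use of relations. Recall that $G$ has *Property $(\tau)$* with respect to $\{G_i\}$ if the Cheeger constants of the corresponding Schreier graphs are bounded away from zero.

**Theorem 1.5.** *Let $G$ be finitely generated, and let $G_1>G_2>\dots$ be finite index subgroups for which the sum in Theorem 1.1 diverges. Then $G$ does not have Property $(\tau)$ with respect to $\{G_i\}$.*

It is natural to try to replace $d(G_i,G_{i+1})$ in Theorem 1.1 by $\dim H_1(G_i;\mathbb F_p)$. Indeed, Lackenby asked in [8, §1] whether a finitely presented group must be large when this dimension grows linearly with the index along a nested sequence. The answer is no.

**Theorem 1.6.** *For every prime $p$ and every integer $k\ge1$, there is a finitely presented group $G$ with Property (T), and normal subgroups $G_1>G_2>\dots$ of $p$-power index, with the following property. Each $G_i$ begins a series $G_i=G_{i,0}>G_{i,1}>\dots>G_{i,k}$ of normal subgroups of $G$ in which every $G_{i,j}/G_{i,j+1}$ is an elementary abelian $p$-group of rank at least $[G:G_{i,j}]$.*

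*In particular, $\dim H_1(G_i;\mathbb F_p)\ge[G:G_i]$ for all $i$, but $G$ is not large.*

So no fixed number of steps of linear rank forces largeness, however deep in the group they occur. The examples are built from expander codes in §6.

Two questions remain unresolved. Although the bound in Theorem 1.2 has the right order, we do not know how slowly the terms of the sum can decay in a single non-large finitely presented group. For instance, we do not know whether they can be comparable to $1/i^2$. Nor do we know whether residual finiteness suffices in Corollary 1.4. The subgroups in Theorem 1.6 have non-trivial intersection, so they do not settle this question or the related Problem 11 of [1].

## 2. Series in large groups

We first dispose of $(1)\Rightarrow(2)$ in Theorem 1.1, using the standard construction (compare [7, §2]). Suppose that a finite index subgroup $G_1$ of $G$ maps onto the free group $F_1$ of rank two. Put $F_{i+1}=[F_i,F_i]F_i^2$, and let $G_i$ be the inverse image of $F_i$. By Schreier's formula, $G_i/G_{i+1}$ is elementary abelian of rank $[G_1:G_i]+1$. Every term of the sum therefore exceeds $1/[G:G_1]$.

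## 3. Partitions of finite covers

We begin with an elementary observation about orbits.

**Lemma 3.1.** *Let $J$ be a finite index subgroup of $H$, and put $d=d(H,J)$. If $V\le H$ is generated by at most $d/2$ elements, then each orbit of $V$ on the right cosets of $J$ has at most $2^{-d/2}[H:J]$ points.*

*Proof.* For $h\in H$, let $W=\langle J,hVh^{-1}\rangle$. The orbit of $Jh$ consists of cosets contained in $Wh$, so it has at most $[W:J]$ points. Adjoining a new element to a subgroup at least halves its index. Hence $H$ is generated by $W$ and at most $\log_2[H:W]$ further elements. This gives $d\le d/2+\log_2[H:W]$, as required. $\square$

Now fix a finite presentation $G=\langle S\mid R\rangle$, with $S$ non-empty and with relations of total length $L$. Fix finite index subgroups $G_1>\dots>G_k$. Write
$$\ell=|S|+L,\qquad n_i=[G:G_i],\qquad d_i=d(G_i,G_{i+1}),\qquad c_i=d_i/n_i .$$
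Let $K_i$ be the cover of the presentation 2-complex corresponding to $G_i$. It has $n_i$ vertices.

Choose a maximal tree in the 1-skeleton of $K_i$. Each edge $e$ then determines an element $g_e$ of $G_i$. These elements generate $G_i$, with one defining relation for each edge of the tree and one for each 2-cell.

Let $\Omega_i$ be the set of right cosets of $G_{i+1}$ in $G_i$. The kernel of the action of $G_i$ on $\Omega_i$ is $N_i$, and we put $Q_i=G_i/N_i$. The vertices of $K_{i+1}$ can be identified with the pairs $(x,\omega)$, where $x$ is a vertex of $K_i$ and $\omega\in\Omega_i$. An edge $e$ from $x$ to $y$ lifts to the edges from $(x,\omega)$ to $(y,\omega g_e)$. Lemma 3.1 gives the following.

$(*)$ *If $E$ is a set of at most $d_i/2$ edges of $K_i$, then each orbit of $\langle g_e:e\in E\rangle$ on $\Omega_i$ has at most $2^{-d_i/2}|\Omega_i|$ points.*

The *weight* of an edge of $K_i$ is one more than the number of times the 2-cells run over it. This depends only on the generator labelling the edge. The edges leaving any vertex have total weight $\ell$, and so do the edges entering it.

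A *partition of $K_i$* will mean a partition $\mathcal P$ of its vertices into *pieces*. An edge is *cut* if its endpoints lie in different pieces. Define
$$b(\mathcal P)=\frac{\text{total weight of the cut edges}}{n_i},\qquad {\rm mesh}(\mathcal P)=\max_{P\in\mathcal P}\frac{|P|}{n_i}.$$
Thus $0\le b(\mathcal P)\le\ell$. The inverse images of the pieces form a partition of each later cover, called the *lift* of $\mathcal P$. Lifting changes neither $b$ nor the mesh.

For a set $U$ of vertices of $K_i$, let $A(U)$ be the subgroup of $Q_i$ generated by the images of those $g_e$ for which both endpoints of $e$ lie in $U$. We call $U$ *small* if $A(U)$ is generated by at most $d_i/2$ of these images. The next two lemmas supply our two operations.

**Lemma 3.2.** *If every piece of a partition $\mathcal P$ of $K_i$ is small, then the lift of $\mathcal P$ to $K_{i+1}$ has a refinement $\mathcal P'$ with $b(\mathcal P')=b(\mathcal P)$ and ${\rm mesh}(\mathcal P')\le 2^{-d_i/2}$.*

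*Proof.* Take the sets $P\times O$, where $P\in\mathcal P$ and $O$ is an orbit of $A(P)$ on $\Omega_i$. An edge of $K_{i+1}$ is cut precisely when its image in $K_i$ is cut. The bound on the mesh is given by $(*)$. $\square$

**Lemma 3.3.** *Let $0<\alpha\le M$. Consider finitely many objects, each with a mass in $[0,\alpha]$, whose total mass is at most $M$. Suppose that some pairs of distinct objects are joined by edges with non-negative weights, of total weight $W$. Then the objects can be grouped into classes of mass at most $2\alpha$, so that the edges lying within classes have total weight at least $W\alpha/(3M)$.*

*Proof.* Start with each object in its own class, and keep uniting two classes whose combined mass is at most $\alpha$. When this stops, at most one class has mass at most $\alpha/2$. So the number $r$ of classes satisfies $r\le 2M/\alpha+1\le 3M/\alpha$.

Label the classes by $\mathbb Z/r\mathbb Z$. For each $t\in\mathbb Z/r\mathbb Z$, form a new grouping by uniting class $u$ with class $t-u$, for all $u$. Every edge lies within a class of at least one of these $r$ groupings. One of them therefore captures weight at least $W/r$. $\square$

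Call an index $i<k$ *active* if $d_i\ge16\ell i$. For such an index, $2^{-d_i/2}\le256^{-i}$. Since $n_i\ge2^{i-1}$, the other indices contribute little:
$$\sum_{i\ \rm inactive}c_i\le16\ell\sum_{i\ge1}\frac{i}{2^{i-1}}=64\ell. \tag{1}$$
A partition of $K_i$ is *fine* if each piece has at most $d_i/(16\ell)$ vertices. When $i$ is active, the partition into single vertices is fine.

**Lemma 3.4.** *Let $i$ be active. Let $\mathcal P$ be a partition of $K_i$ that has mesh at most $\eta$ and is not fine, and let $\mathcal Q$ be a fine refinement of $\mathcal P$. Then the lift of $\mathcal P$ to $K_{i+1}$ has a refinement $\mathcal Q'$ with mesh at most $256^{-i}$ and*
$$b(\mathcal Q')\le b(\mathcal Q)-\frac{c_i}{48\ell\eta}\,\big(b(\mathcal Q)-b(\mathcal P)\big).$$

*Proof.* Put $\alpha=d_i/(16\ell)$ and $M=\eta n_i$. As $\mathcal P$ is not fine, $M>\alpha$. Inside each piece of $\mathcal P$, apply Lemma 3.3 to the pieces of $\mathcal Q$, taking the mass of a piece to be its number of vertices. The edges involved are those cut by $\mathcal Q$ but not by $\mathcal P$, and their total weight is $n_i(b(\mathcal Q)-b(\mathcal P))$.

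We obtain a refinement of $\mathcal P$ in which a proportion at least $\alpha/(3M)=c_i/(48\ell\eta)$ of this weight is no longer cut. Each new piece has at most $d_i/(8\ell)$ vertices. It therefore spans at most $d_i/8$ edges, and so is small. Now apply Lemma 3.2. $\square$

We cannot simply iterate this lemma. The next value of $c_i$ may be far smaller than the mesh just obtained, and then the new partition is not fine. The following proposition repairs this. It says that any partition can be made fine, with only a slight increase in $b$, by spending a part of the sum roughly proportional to its mesh.

Let $\sigma(a,j)$ be the sum of $c_i$ over the active indices with $a\le i<j$. Put $\epsilon_i=192\cdot128^{-i}\ell$, and note that $\sum_{i\ge1}\epsilon_i<2\ell$.

**Proposition 3.5.** *Let $1\le a\le k$, and let $\mathcal P$ be a partition of $K_a$ with mesh at most $\eta$. Then there is an index $j$, with $a\le j\le k$, such that*

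(I) *either $j=k$, or $j$ is active and the lift of $\mathcal P$ to $K_j$ has a fine refinement $\mathcal Q$ with $b(\mathcal Q)\le b(\mathcal P)+2^{-a}\ell$;*

(II) $\sigma(a,j)\le 96\cdot2^a\eta\ell+\sum_{a\le i<j}\epsilon_i$.

*Proof.* We use downward induction on $a$. If there is no active index $i\ge a$, take $j=k$. This covers the case $a=k$.

Otherwise, we construct indices $j_1<j_2<\dots$. Whenever $j_t<k$, it will be active, and it will come with a fine refinement $\mathcal Q_t$ of the lift of $\mathcal P$ to $K_{j_t}$. Let $j_1$ be the first active index that is at least $a$, and let $\mathcal Q_1$ be the partition into single vertices.

Suppose that $j_t$ has been defined. We stop, and put $j=j_t$, in any of the following cases:

- $j_t=k$;
- the lift of $\mathcal P$ to $K_{j_t}$ is fine;
- $b(\mathcal Q_t)\le b(\mathcal P)+2^{-a}\ell$.

In each case, (I) holds. If we do not stop, Lemma 3.4 gives a partition $\mathcal Q_t'$ of $K_{j_t+1}$, refining the lift of $\mathcal P$, with mesh at most $256^{-j_t}$ and
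$$b(\mathcal Q'_t)\le b(\mathcal Q_t)-\frac{2^{-a}c_{j_t}}{48\eta}. \tag{2}$$
Since $j_t+1>a$, the inductive hypothesis applies to $\mathcal Q_t'$. It provides the index $j_{t+1}$ and, if $j_{t+1}<k$, a fine partition $\mathcal Q_{t+1}$ with
$$b(\mathcal Q_{t+1})\le b(\mathcal Q'_t)+2^{-j_t-1}\ell. \tag{3}$$
Moreover $96\cdot2^{j_t+1}\cdot256^{-j_t}\ell=\epsilon_{j_t}$, so it also gives
$$\sigma(j_t+1,j_{t+1})\le\sum_{j_t\le i<j_{t+1}}\epsilon_i. \tag{4}$$

Suppose that the process stops at $j=j_s$. The quantity $b$ starts at no more than $\ell$ and is never negative. The increases allowed by (3) total at most $\ell$. So the decreases in (2) total at most $2\ell$, which means that
$$\sum_{t<s}c_{j_t}\le96\cdot2^a\eta\ell .$$
Adding the inequalities (4), for $t<s$, gives (II). $\square$

*Proof of Theorem 1.5.* Pull the subgroups back to the free group on a finite generating set $S$. This changes neither the sum nor the Schreier graphs. So we may assume that $R$ is empty. Then $\ell=|S|$, all weights are $1$, and $K_i$ is the Schreier graph of $G_i$.

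Fix $a$. By (1) and the divergence of the sum, we may choose $k$ so that $\sigma(a,k)>96\cdot2^a\ell+2\ell$. Apply Proposition 3.5 to the partition of $K_a$ with one piece, taking $\eta=1$. By (II), $j<k$. So $K_j$ has a fine partition with at most $2^{-a}|S|n_j$ cut edges.

Since $d_j\le|S|n_j$, each piece has at most $n_j/16$ vertices. By averaging, some piece $P$ is joined to its complement by at most $2^{1-a}|S||P|$ edges. The Cheeger constant of $K_j$ is thus at most $2^{1-a}|S|$, and $a$ was arbitrary. $\square$

## 4. Proof of the main theorem

Lemma 3.4 reduces $b$ by a certain proportion at each step. We now show that, if there is no free quotient, $b$ can be reduced by a fixed multiple of $c_i$, however small $b$ has already become. This cannot continue for long.

A relation of length $m>3$ may be replaced by $m-2$ relations of length three, by introducing $m-3$ new generators. After this has been done for all relations, the new value of $\ell$ is at most $4(|S|+L)$, where $S$ and $L$ refer to the original presentation. As $4\cdot162<650$, Theorem 1.2 reduces to the following statement.

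**Theorem 4.1.** *In the notation of §3, suppose that every relation has length at most three, and that no $N_i$ maps onto a non-abelian free group. Then $\sum_{i<k}c_i\le162\ell$.*

Let $P$ be a piece of a partition of $K_i$. An edge with both endpoints in $P$ is a *border edge* of $P$ if it lies on a 2-cell having a vertex outside $P$. Let $B(P)\le A(P)$ be generated by the images of the $g_e$, as $e$ runs over the border edges of $P$. Call $P$ *exceptional* if $B(P)\ne A(P)$.

**Lemma 4.2.** *If a partition of $K_i$ has at least three exceptional pieces, then $N_i$ maps onto a non-abelian free group.*

*Proof.* Let $C\le Q_i$ be generated by the images of the $g_e$, as $e$ runs over all cut edges and all border edges. Form a star-shaped graph of finite groups. Its central vertex group is $C$. For each piece $P$, it has an outer vertex group $A(P)$, joined to the centre by the edge group $B(P)$. Let $\Pi$ be its fundamental group.

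We define $\phi\colon G_i\to\Pi$ on generators. If $e$ is cut, send $g_e$ to its image in the vertex group $C$. If both endpoints of $e$ lie in $P$, send $g_e$ to its image in the vertex group $A(P)$. For a border edge, this element lies in $B(P)$, and so may equally be regarded as an element of $C$.

Each defining relation of $G_i$ involves either only edges within one piece, or only cut edges and border edges. It is therefore evaluated in a single vertex group, where it holds because it holds in $Q_i$. Hence $\phi$ is a homomorphism. Its image contains every vertex group, so it is surjective.

The inclusions of the vertex groups in $Q_i$ induce a homomorphism $\psi\colon\Pi\to Q_i$, and $\psi\phi$ is the quotient map. Thus $\phi(N_i)=\ker\psi$. Since $\psi$ is injective on the vertex groups, its kernel acts freely on the Bass–Serre tree of $\Pi$ (see [15]). The quotient is a finite connected graph $Y$ with $\pi_1(Y)\cong\ker\psi$ and
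$$\frac{\chi(Y)}{|Q_i|}=\frac1{|C|}+\sum_P\left(\frac1{|A(P)|}-\frac1{|B(P)|}\right).$$
No summand is positive. An exceptional piece contributes at most $-1/(2|B(P)|)$, which is at most $-1/(2|C|)$. So $\chi(Y)<0$, and $\ker\psi$ is a non-abelian free group. $\square$

**Lemma 4.3.** *Under the hypotheses of Theorem 4.1, let $i$ be active and let $\mathcal Q$ be a fine partition of $K_i$. Then $K_{i+1}$ has a partition $\mathcal Q'$ with mesh at most $256^{-i}$ and*
$$b(\mathcal Q')\le b(\mathcal Q)-c_i/48 .$$

*Proof.* This time, define the mass $m(P)$ of a piece to be the total weight of the cut edges with an endpoint in $P$. Since $\mathcal Q$ is fine,
$$m(P)\le2\ell|P|\le d_i/8 .$$
The total mass is $M=2W$, where $W=n_ib(\mathcal Q)$ is the weight of the cut edges.

*Claim.* If $U$ is a union of pieces with total mass $m$, then $A(U)$ is generated by the images of at most $m+d_i/8$ edges spanned by $U$.

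A border edge of $P$ is one side of a triangular 2-cell whose other two sides are cut edges meeting $P$. So the number of border edges of $P$ is at most the number of times the 2-cells run over cut edges meeting $P$. By the definition of weight, the border edges of $P$ and the cut edges meeting $P$ together number at most $m(P)$.

To generate $A(U)$, it suffices to use the cut edges spanned by $U$, the border edges of its pieces, and all edges within its exceptional pieces. By Lemma 4.2, there are at most two exceptional pieces, and these span at most $2|S|d_i/(16\ell)\le d_i/8$ edges. This proves the claim.

Apply the claim to the set of all vertices. As $Q_i$ is transitive on $\Omega_i$, property $(*)$ shows that $M+d_i/8>d_i/2$. In particular, $M\ge d_i/8$.

We may therefore apply Lemma 3.3 to the pieces of $\mathcal Q$, with $\alpha=d_i/8$. The resulting classes have mass at most $d_i/4$, so they are small, by the claim. The weight of the cut edges has dropped by at least
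$$\frac{W\alpha}{3M}=\frac{\alpha}{6}=\frac{d_i}{48}.$$
Lemma 3.2 now gives $\mathcal Q'$. $\square$

*Proof of Theorem 4.1.* By (1), we may assume that some index is active. Let $j_1$ be the first one, and let $\mathcal Q_1$ be the partition of $K_{j_1}$ into single vertices.

Given an active index $j_t$ and a fine partition $\mathcal Q_t$ of $K_{j_t}$, Lemma 4.3 provides a partition $\mathcal Q_t'$ of $K_{j_t+1}$ with mesh at most $256^{-j_t}$ and
$$b(\mathcal Q_t')\le b(\mathcal Q_t)-c_{j_t}/48 .$$
Apply Proposition 3.5 to $\mathcal Q_t'$. This gives an index $j_{t+1}$ satisfying (4) and, if $j_{t+1}<k$, a fine partition $\mathcal Q_{t+1}$ satisfying (3). Continue until $j_s=k$.

As before, the decreases in $b$ total at most $2\ell$. So $\sum_{t<s}c_{j_t}\le96\ell$. By (4), the remaining active indices contribute less than $2\ell$. By (1), the inactive ones contribute at most $64\ell$. The whole sum is therefore at most $162\ell$. $\square$

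This proves Theorem 1.2. Applying it to a long enough initial segment of an infinite series gives $(2)\Rightarrow(1)$ of Theorem 1.1.

**Remark 4.4.** The proof of Theorem 4.1 used nothing about the numbers $d_i$ except $(*)$. So the theorem holds, with $c_i=d_i/n_i$, for any positive numbers $d_i$ that satisfy $(*)$.

## 5. Groups with positive rank gradient

We now deduce Corollaries 1.3 and 1.4.

*Proof of Corollary 1.3.* A large group has a finite index subgroup mapping onto a dense subgroup of the free profinite group of rank two. The latter has rank gradient $1$.

Conversely, let $H$ have finite index in $G$, and suppose that $H$ maps with dense image to a profinite group $U_1$ of rank gradient $r>0$. The rank of a finitely generated profinite group is attained in one of its finite continuous quotients. So we may recursively choose an open normal subgroup $U_{i+1}$ of $U_i$ with
$$d(U_i/U_{i+1})=d(U_i)>r\,[U_1:U_i].$$
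Let $G_i$ be the inverse image of $U_i$ in $H$. By density, $[H:G_i]=[U_1:U_i]$ and $G_i/G_{i+1}\cong U_i/U_{i+1}$. Every term of the sum in Theorem 1.1 thus exceeds $r/[G:H]$, and so $G$ is large. $\square$

The same series may be used in Theorem 1.5. Hence a finitely generated group that has Property $(\tau)$ with respect to all its finite index subgroups never maps densely to a profinite group of positive rank gradient.

*Proof of Corollary 1.4.* Fix a finite presentation with relations of length at most three. We build a series recursively, starting from $G_1=G$.

Given $G_i$, choose a maximal tree in $K_i$. Only finitely many subgroups of $G_i$ are generated by sets of the elements $g_e$. Since $G$ is LERF, each of these that is proper lies in a proper finite index subgroup of $G_i$. So there is a finite index normal subgroup $G_{i+1}$ of $G_i$ such that all these proper subgroups have proper image in $Q_i=G_i/G_{i+1}$. The trivial subgroup is among them, so $G_{i+1}\neq G_i$.

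We check that $(*)$ holds with $d_i=d(G_i)$. Let $E$ be a set of at most $d_i/2$ edges. Add edges to $E$ one at a time, each time enlarging the subgroup of $Q_i$ that they generate, until this subgroup is $Q_i$. The edges then generate $G_i$, so at least $d_i/2$ were added. Each addition at least doubled the order of the subgroup. Hence the image of $\langle g_e:e\in E\rangle$ has index at least $2^{d_i/2}$ in $Q_i$. Its orbits on $\Omega_i=Q_i$ are its cosets, and $(*)$ follows.

As the rank gradient is positive, $\sum_i d(G_i)/[G:G_i]$ diverges. By Remark 4.4, $G$ is large. $\square$

## 6. Non-large groups with linear growth of homology

This section contains the proof of Theorem 1.6. Lackenby showed in [8] that a counterexample to his question would yield asymptotically good codes. We go in the opposite direction, starting from the expander codes of Tanner [18] and Sipser and Spielman [17].

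The use of codes to make finite semidirect products expand is due to Alon, Lubotzky and Wigderson [2], and was iterated by Meshulam and Wigderson [11]. We verify Property (T) by the standard method of invariant measures on a dual group (see [4]). For the basic facts about Property (T), we refer to [3].

If $M$ is a module for $\Gamma$ and $\Delta\le\Gamma$, let $M_\Delta$ denote the largest quotient of $M$ on which $\Delta$ acts trivially.

**Proposition 6.1.** *Let $\Gamma$ be a discrete group with Property (T), and let $p$ be a prime. Then there is a finitely generated $\mathbb F_p\Gamma$-module $M$ such that $M\rtimes\Gamma$ has Property (T), and $\dim M_\Delta\ge[\Gamma:\Delta]$ for every finite index normal subgroup $\Delta$ of $\Gamma$.*

*Proof.* The Gilbert–Varshamov bound [10] gives a constant $\delta>0$ with the following property. For all large $D$, there is a subspace $C$ of $\mathbb F_p^D$, of codimension at most $D/4$, whose non-zero vectors all have at least $\delta D$ non-zero coordinates.

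Consider the averaging operator over a finite generating set of $\Gamma$ that contains the identity. By Property (T), its norm is bounded away from $1$, uniformly over the unitary representations with no non-zero invariant vector. Taking a high power, we obtain a list $t_1,\dots,t_D$ of elements of $\Gamma$ such that
$$\Big\|\frac1D\sum_{j=1}^D\pi(t_j)\Big\|\le\frac\delta2 \tag{5}$$
for every such representation $\pi$. By repeating the list, we may assume that $D\ge2$ and that a subspace $C$ as above exists.

Let $M$ be the left $\mathbb F_p\Gamma$-module with generators $m_1,\dots,m_D$ and relations
$$\sum_jh_jm_j=0,\qquad\sum_jh_jt_j^{-1}m_j=0,$$
where $(h_1,\dots,h_D)$ runs over a basis of $C^\perp$. There are at most $D/2$ relations. So $M_\Delta$ is the quotient of a space of dimension $D[\Gamma:\Delta]$ by the span of at most $(D/2)[\Gamma:\Delta]$ vectors. This gives the bound on its dimension.

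Let $X={\rm Hom}(M,\mathbb F_p)$ be the compact dual group. For $x\in X$ and $\gamma\in\Gamma$, write $x_j(\gamma)=x(\gamma m_j)$. The relations say that both
$$u(x,\gamma)=(x_1(\gamma),\dots,x_D(\gamma))\quad\text{and}\quad v(x,\gamma)=(x_1(\gamma t_1^{-1}),\dots,x_D(\gamma t_D^{-1}))$$
lie in $C$. The group $\Gamma$ acts on $X$ by $(gx)_j(\gamma)=x_j(g^{-1}\gamma)$. For an invariant probability measure $\mu$ on $X$, put
$$s(\mu)=\frac1D\sum_j\mu\{x:x_j(1)\ne0\}.$$

*Claim.* Every invariant probability measure satisfies $\mu(X\setminus\{0\})\le2\delta^{-2}s(\mu)$.

By ergodic decomposition, we may assume that $\mu$ is ergodic. We may also assume that it is not the point mass at $0$. Let $U=\{x:u(x,1)\ne0\}$ and $V=\{x:v(x,1)\ne0\}$, and put $\theta=\max\{\mu(U),\mu(V)\}$. The translates of $U$ cover $X\setminus\{0\}$, so $\theta>0$.

The choice of $C$ gives $s(\mu)\ge\delta\mu(U)$. By invariance, the events $x_j(t_j^{-1})\ne0$ and $x_j(1)\neq0$ have equal measure, so also $s(\mu)\ge\delta\mu(V)$. Thus $s(\mu)\ge\delta\theta$.

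If $x_j(1)\ne0$, then $u(x,1)$ and $v(x,t_j)$ are both non-zero, and so $x\in U\cap t_jV$. By ergodicity, (5) applies to the orthogonal complement of the constants in $L^2(X,\mu)$. Therefore
$$\delta\theta\le s(\mu)\le\frac1D\sum_j\mu(U\cap t_jV)\le\mu(U)\mu(V)+\frac\delta2\sqrt{\mu(U)\mu(V)}\le\theta^2+\frac{\delta\theta}2 .$$
Hence $\theta\ge\delta/2$ and $s(\mu)\ge\delta^2/2$, which proves the claim.

Now let $\pi$ be a unitary representation of $M\rtimes\Gamma$ with almost invariant vectors. Since $\Gamma$ has Property (T), these vectors are close to $\Gamma$-invariant ones. So there is a $\Gamma$-invariant unit vector $\xi$ for which all the norms $\|\pi(m_j)\xi-\xi\|$ are as small as we wish.

The spectral measure $\mu$ of $\xi$, for the abelian group $M$, is a $\Gamma$-invariant probability measure on $X$, and
$$\|\pi(m_j)\xi-\xi\|^2\ge|e^{2\pi \sqrt{-1}/p}-1|^2\,\mu\{x:x_j(1)\ne0\}.$$
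We can thus arrange that $s(\mu)<\delta^2/2$. By the claim, $\mu(\{0\})>0$. This says that the projection of $\xi$ to the subspace of $M$-invariant vectors is non-zero. As $M$ is normal, this projection is still $\Gamma$-invariant. It is therefore fixed by $M\rtimes\Gamma$. $\square$

*Proof of Theorem 1.6.* Let $\Gamma_0$ be the principal congruence subgroup of level $p$ in ${\rm SL}(3,\mathbb Z)$, which has Property (T). For $0\le j<k$, let $M_j$ be the module that Proposition 6.1 provides for $\Gamma_j$, and put $\Gamma_{j+1}=M_j\rtimes\Gamma_j$.

A theorem of Shalom [16, Theorem 6.7] states that every discrete group with Property (T) is a quotient of a finitely presented group with Property (T). Let $G$ be such a finitely presented group mapping onto $\Gamma_k$, and hence onto each $\Gamma_j$.

Let $\Delta_{i,0}$ be the principal congruence subgroup of level $p^i$. It is normal in $\Gamma_0$, with $p$-power index. Recursively, let $\Delta_{i,j+1}$ be the kernel of the surjection
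$$\Gamma_{j+1}\longrightarrow(M_j)_{\Delta_{i,j}}\rtimes(\Gamma_j/\Delta_{i,j}).$$
Let $G_{i,j}$ be the inverse image of $\Delta_{i,j}$ in $G$, and put $G_i=G_{i,0}$. These subgroups are normal, and $G_{i,j}/G_{i,j+1}\cong(M_j)_{\Delta_{i,j}}$. This is an elementary abelian $p$-group of rank at least $[\Gamma_j:\Delta_{i,j}]=[G:G_{i,j}]$.

Finally, every finite index subgroup of $G$ has Property (T), and so has finite abelianisation. Hence $G$ is not large. $\square$

These examples show that the bound in Theorem 1.2 has the right order. Take $k=1$, and put $n=[G:G_i]$. The Reidemeister–Schreier process gives a presentation of $G_i$ with $|S|+L=O(n)$. Regarded as a series in the non-large group $G_i$, the pair $G_i>G_{i,1}$ has sum at least $n$. So $650(|S|+L)$ cannot be replaced by any function that is $o(|S|+L)$.
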